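# Porous Medium Equations with Logistic Growth: Classification of Entire Solutions and Position of the Free Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study
$$\partial_t\rho=\nabla\cdot(a(x)\nabla\rho^m)+\rho\,(1-V(x)\rho^{m-1}),\qquad x\in\mathbb R^n,\quad m>1,$$
where $a$ and $V$ are measurable and lie between positive constants. This is the tumor growth model in an arbitrary medium. For $m=2$ it is the porous Fisher-KPP equation. We prove that $\rho\mapsto h=\int_{\mathbb R}e^{-t}\rho^m\,dt$ is a bijection from all bounded nonnegative entire solutions onto the nonnegative superharmonic functions of the linear operator $-\nabla\cdot a\nabla+V$, with $+\infty$ included. The point $x$ is invaded at time $-\log\inf_{B_1(x)}h+O(1)$. For the Cauchy problem with any bounded data, the same holds with $h$ the Green potential of the data.

For a general monostable reaction in a homogeneous medium, we show that a linear formula still locates the free boundary up to $O(1)$, for initial supports of any shape. We also show that the entire solutions which arrive from infinity correspond bijectively to the nonzero finite measures on the sphere.

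2020 **MSC.** 35B08; 35B40; 35K57; 35K65; 35R35; 35Q92.

## 1. Introduction

Population and tissue growth with pressure-driven motion are modeled by
$$\partial_t\rho=\Delta\rho^m+f(\rho),\qquad x\in\mathbb R^n,\quad n\ge2,\quad m>1,\tag{1.1}$$
where we assume
$$f\in C^1[0,1],\qquad f(0)=f(1)=0,\qquad f>0\text{ in }(0,1),\qquad f'(0)>0>f'(1).\tag{1.2}$$
The two standard examples are the Fisher-KPP reaction $f=\rho-\rho^2$ and the tumor growth law of [22]. In the latter the growth rate is an affine function of the pressure $P=\frac m{m-1}\rho^{m-1}$, so that $f=\rho-\rho^m$ after scaling. If the permeability and the carrying capacity vary in space, the tumor growth model becomes
$$\partial_t\rho=\rho-\mathcal L\rho^m,\qquad \mathcal L:=-\nabla\cdot(a(x)\nabla)+V(x).\tag{1.3}$$
Here the symmetric matrix $a$ and the function $V$ are measurable, with $\Lambda^{-1}\le a,V\le\Lambda$.

The slowest traveling wave of (1.1) has a free boundary [1, 10]. Its stability on the line was studied by Biró [3] and by Kamin and Rosenau [20]. For the Fisher-KPP reaction, Du, Quirós and Zhou [8] proved that radial solutions converge to this wave with a logarithmic delay. This locates the free boundary up to $O(1)$ for compactly supported data. For such data, He [17] obtained a local convergence rate, and showed that the pressure is eventually Lipschitz and the free boundary eventually $C^{1,\alpha}$. That paper is our starting point.

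These works concern a homogeneous medium and, in several dimensions, bounded supports. A general theory of the large time behavior has to answer two questions. Where is the free boundary for arbitrary data? And which solutions exist for all $t\in\mathbb R$? Every large time limit is such an entire solution.

For linear diffusion these questions have a long history. Hamel and Nadirashvili [15] built entire solutions of the Fisher-KPP equation from measures. Their conjecture on the completeness of this family is the subject of recent work of Guo, Wang and Zhou [12]. Unbounded initial supports were studied by Hamel and Rossi [16]. For bistable reactions, Hamel [14] and Guo and Wang [11] constructed fronts of changing shape, and [11] characterizes those with finitely many facets. Wang [25] proved that the level sets of fronts are Lipschitz graphs over space. Monneau, Roquejoffre and Roussier-Michon [21] used Laplace transforms of measures on a sphere to construct traveling graphs of forced mean curvature flow. The formula in Theorem 2.4(2) is modeled on theirs. For degenerate diffusion we know of no classification of entire solutions, and of no $O(1)$ estimate for general supports or general media.

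We answer both questions completely for (1.3), in every medium. For (1.1) with general $f$, we locate the free boundary for supports of any shape, and we classify the entire solutions which arrive from infinity. The other entire solutions of (1.1), such as the fast positive waves, are classified here only for the tumor growth law.

The argument for (1.3) combines the change of variables of Gurtin and MacCamy [13], also used in [20], with the potential method of Pierre [23], developed in [4, 6]. The argument for (1.1) uses barriers of Fife-McLeod type [9] and the sliding method of [2].

**Definition 1.1 (Weak solution).** A *solution* is a bounded, continuous, nonnegative distributional solution with $\rho^m\in L^2_{loc}H^1_{loc}$. Solutions of (1.1) take values in $[0,1]$, and initial data are attained in $L^1_{loc}$. A solution on $\mathbb R^n\times\mathbb R$ is *entire*. A *front* is an entire solution $\rho\not\equiv0$ of (1.1) which, on each compact subset of $\mathbb R^n$, vanishes for all sufficiently negative $t$.

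We use the standard well-posedness and comparison theory [24] and the interior Hölder estimates [7]. Solutions of (1.1) are classical where they are positive. A subsolution $u$ and a supersolution $v$ of (1.1) satisfy Kato's inequality [5]:
$$\partial_t(u-v)_+\le\Delta(u^m-v^m)_++\mathbf 1_{u>v}\,(f(u)-f(v)).$$
Balls $B_r(x)$ are closed, $\mathbb S$ is the unit sphere, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

*Organization of this paper.* Section 2 states the results. Section 3 treats (1.3). Section 4 constructs barriers for (1.1), Section 5 locates its free boundary, and Section 6 classifies its fronts.

## 2. Main results

Let $\mathcal S$ be the set of pointwise limits of nondecreasing sequences of continuous nonnegative weak supersolutions of $\mathcal L$ in $\mathbb R^n$. It consists of the nonnegative $\mathcal L$-superharmonic functions and the constant $+\infty$. Put $\underline h(x):=\inf_{B_1(x)}h$.

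**Theorem 2.1 (Classification in an arbitrary medium).** *The map*
$$\rho\longmapsto h(x):=\int_{-\infty}^{\infty}e^{-t}\rho^m(x,t)\,dt$$
*is a bijection from the entire solutions of (1.3) onto $\mathcal S$. Denote its inverse by $h\mapsto\rho_h$. Then $\bar\rho:=\rho_{+\infty}$ is the only nonzero steady state, and $\inf\bar\rho>0$.*

**Theorem 2.2 (Large time behaviors in an arbitrary medium).** *There are $C,\gamma>0$, depending only on $n,m,\Lambda$, such that the following hold for $h,h_1,h_2\in\mathcal S\setminus\{0,+\infty\}$.*

1. *$\rho_h(x,t)\le C(e^t\underline h(x))^{\gamma}$ and $0\le\bar\rho(x)-\rho_h(x,t)\le C(e^t\underline h(x))^{-\gamma}$.*
2. *If $\mathcal Lh=0$ in $B_2(x)$ and $e^th(x)\le C^{-1}$, then $\rho_h(x,t)=0$.*
3. *If $e^{-\delta}h_1\le h_2\le e^\delta h_1$ on $B_R(x)$, then $|\rho_{h_1}-\rho_{h_2}|(x,t)\le C(\delta+e^{-R})^\gamma$ for all $t$.*
4. *The solution with bounded initial data $\rho_0\ge0$ is*
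$$\rho(x,t)=e^{t-t'}\rho_h(x,t'),\qquad h=\mathcal L^{-1}\rho_0,\qquad e^{(m-1)t'}=e^{(m-1)t}-1.$$

*In particular, $|t+\log\mathcal L^{-1}\rho_0(x)|\le C$ at every free boundary point with $t\ge1$ and $\operatorname{dist}(x,\operatorname{supp}\rho_0)>3$.*

**Remark 2.1.** Let $\mathcal L=1-\Delta$. By the Riesz-Martin representation, the entire solutions other than $1$ correspond bijectively to the functions
$$h=(1-\Delta)^{-1}\sigma+\int_{\mathbb S}e^{x\cdot\omega}d\mu(\omega).$$
Here $\mu\ge0$ is a finite measure, and $\sigma\ge0$ is a measure on $\mathbb R^n$ with $\int\langle y\rangle^{-(n-1)/2}e^{-|y|}d\sigma<\infty$.

The function $h=e^{x_1}$ gives the wave $U_*(t+x_1)$, where $U_*$ is the translate of $(1-e^{-(m-1)\xi/m})_+^{1/(m-1)}$ with $\int e^{-\xi}U_*^m=1$. For compactly supported $\rho_0\not\equiv0$, Theorem 2.2 and the asymptotics of the Green function give the limit with an explicit shift:
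$$\rho(x,t)-U_*\Big(t-|x|-\tfrac{n-1}2\log(2\pi|x|)+\log\tfrac12\!\int e^{y\cdot x/|x|}\rho_0(y)\,dy\Big)\to0$$
uniformly in $x\neq 0$ as $t\to\infty$.

We turn to (1.1). Let $c>0$ be the minimal speed and $U$ the sharp wave [1, 10], so that
$$cU'=(U^m)''+f(U),\qquad U(0)=\tfrac12,\qquad U(+\infty)=1.$$
There is $\xi_0<0$ such that $U=0$ on $(-\infty,\xi_0]$, $U'>0$ on $(\xi_0,\infty)$, and $(U^m)'/U\to c$ as $\xi\downarrow\xi_0$. Define
$$D=mU^{m-1},\qquad W=\big((U^m)'\big)^2\exp\Big(-\int_0^\xi\frac cD\Big),\qquad d=\frac{\int_{\xi_0}^\infty W}{\int_{\xi_0}^\infty W/D},\qquad\lambda=\frac c{2d}.$$

**Theorem 2.3 (Position of the free boundary).** *Let $\emptyset\ne E\subset\mathbb R^n$ be arbitrary, $r_0>0$, $r_1\ge1$ and $\Omega=\bar E+B_{r_1}$. Let $\rho$ solve (1.1) with $0\le\rho_0\le\mathbf 1_\Omega$ and $\rho_0\ge r_0$ on $E+B_{r_0}$. Set*
$$\Xi(x,t):=\log\Big(t^{-\frac{n-1}2}\int_\Omega e^{\lambda(ct-|x-y|)}dy\Big).$$
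*There is $C=C(n,m,f,r_0,r_1)$ such that, for $t\ge1$,*
$$\rho=0\ \text{ where }\Xi\le-C,\qquad\quad\rho\ge1-C\,\Xi^{-3/2}\ \text{ where }\Xi\ge C.$$

For bounded $E$ this gives the position $|x|=ct-\frac{(n-1)d}c\log t+O(1)$, which is the law found in [8] for the Fisher-KPP reaction.

**Theorem 2.4 (Classification of fronts).** *For every front, the equation $\rho(x,T(x))=\frac12$ defines a $c^{-1}$-Lipschitz function $T$. The free boundary is the graph of a $c^{-1}$-Lipschitz function $T_0$, and the weak limit*
$$\mu[\rho]:=\lim_{r\to\infty}r^{\frac{n-1}2}e^{-\lambda(r+cT(r\omega))}\,d\omega$$
*exists. Moreover:*

1. *The map $\rho\mapsto\mu[\rho]$ is a homeomorphism from the fronts, with locally uniform convergence, onto the nonzero finite nonnegative measures on $\mathbb S$, with weak convergence. One has $\rho_1\le\rho_2$ if and only if $\mu[\rho_1]\le\mu[\rho_2]$.*
2. *With $C=C(n,m,f)$, for all $x$,*
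$$|T(x)-T_0(x)|+\Big|\lambda c\,T_0(x)+\log\int_{\mathbb S}e^{\lambda x\cdot\omega}d\mu[\rho](\omega)\Big|\le C.$$
3. *$\mu[\rho(\cdot+y,\cdot+\tau)]=e^{\lambda(c\tau+y\cdot\omega)}\mu[\rho]$.*

**Remark 2.2.** By (1) and (3), the fronts which travel with a constant velocity $\mathbf v$ correspond to the nonzero measures on $\{\omega\in\mathbb S:\mathbf v\cdot\omega=-c\}$. This gives all V-shaped, pyramidal and conical fronts at once.

## 3. The tumor growth law in an arbitrary medium

In this section $C,\gamma>0$ depend on $n,m,\Lambda$ and may change from line to line. We use four standard facts about $\mathcal L$.

- **(L1)** For bounded $\sigma$, the Green potential $\mathcal L^{-1}\sigma$ is continuous and is the only bounded weak solution of $\mathcal Lv=\sigma$.
- **(L2)** If $\mathcal LH=0$ in $B_R(x)$ and $H=1$ on the boundary, then $H>0$ and $H(x)\le Ce^{-\gamma R}$.
- **(L3)** For $h\in\mathcal S$, the weak Harnack inequality gives $\int_{B_1(x)}h\le C\underline h(x)$ and $\underline h(x)\le Ce^{C|x-y|}\underline h(y)$.
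- **(L4)** Every $h\in\mathcal S$ is the increasing limit of potentials $h_j=\mathcal L^{-1}\sigma_j$ with $\sigma_j\ge0$ bounded. One may take $h_j=(1+\mathcal L/j)^{-1}\min(h,j)$.

Let $\rho$ be entire. Comparison with the equation $\dot z=z-z^m/\Lambda$ gives $\rho^{m-1}\le\Lambda$. Put $v=\mathcal L^{-1}\rho$. Integrating (1.3) in time and using (L1), we obtain the pointwise identity
$$\partial_tv=v-\rho^m,\qquad\text{hence}\qquad e^{-t}v(x,t)=\int_t^\infty e^{-s}\rho^m(x,s)\,ds.\tag{3.1}$$
Thus the supersolutions $e^{-t}v(\cdot,t)$ increase to $h$ as $t\to-\infty$, and $h\in\mathcal S$. We call $h$ the potential of $\rho$. The solution $\rho(\cdot,\cdot+s)$ has potential $e^sh$.

In the variables $\tau=e^{(m-1)t}/(m-1)$, $u=e^{-t}\rho$ and $y=e^{-t}v$, we have
$$\mathcal Ly=u,\qquad\partial_\tau y=-u^m,\qquad u+y\le C\tau^{-1/(m-1)},\qquad y(\cdot,0^+)=h.\tag{3.2}$$

**Lemma 3.1 (Local comparison).** *Let $\rho_1,\rho_2$ be entire solutions with $\min(h_1,M)\le h_2$ on $B_R(x_0)$. Then*
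$$v_1(x_0,0)\le v_2(x_0,0)+C(M^{-1}+e^{-R})^\gamma.$$

*Proof.* Take $H$ from (L2). After decreasing $M$, we may assume $M\le H(x_0)^{-1/2}$. By (3.2) there is $\varepsilon=CM^{1-m}$ with $y_1\le M$ for $\tau\ge\varepsilon$. Then $y_1(\cdot,\varepsilon)\le\min(h_1,M)\le h_2$ on $B_R(x_0)$. Set
$$Z(x,\tau)=\frac{y_1(x,\varepsilon+\tau)-y_2(x,\delta+\tau)}{H(x)}.$$
We have $Z\le M$ on $\partial B_R(x_0)$. By Dini's theorem, $Z(\cdot,0)\le M$ for small $\delta>0$.

Suppose that $Z(\cdot,\tau)$ has a maximum larger than $M$ at $x_1$. If $u_1(x_1,\varepsilon+\tau)<u_2(x_1,\delta+\tau)$, then $(Z-Z(x_1,\tau))H$ would be a strict subsolution of $\mathcal L$ near $x_1$ with interior maximum zero. This contradicts the strong maximum principle. Hence $\partial_\tau Z(x_1,\tau)\le0$ by (3.2). Since $\partial_\tau Z$ is continuous, $Z\le M$ for all $\tau$.

Let $\delta\to0$ and take $\tau=1/(m-1)$. As $|\partial_\tau y_1|\le C$ from that time on, we get $v_1(x_0,0)-v_2(x_0,0)\le C\varepsilon+MH(x_0)$. This proves the lemma. ∎

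**Proof of Theorem 2.1.** Letting $M,R\to\infty$ in Lemma 3.1 and translating in time, we find
$$h_1\le h_2\ \Longrightarrow\ v_1\le v_2.\tag{3.3}$$
This gives injectivity.

Let $\rho$ solve the Cauchy problem with bounded data $\rho_0$. As a function of $\tau=(e^{(m-1)t}-1)/(m-1)$, the function $u=e^{-t}\rho$ solves $\partial_\tau u=-\mathcal Lu^m$ for $\tau>0$. By comparison, $u\le\min(\|\rho_0\|_\infty,C\tau^{-1/(m-1)})$. Reversing the change of variables that led to (3.2), we obtain an entire solution with potential $\mathcal L^{-1}\rho_0$. This proves Theorem 2.2(4).

Now let $h\in\mathcal S$ and take $h_j$ from (L4). By the Hölder estimates, a subsequence of $\rho_{h_j}$ converges locally uniformly to an entire solution $\rho$. By (3.3), $e^{-t}v_j\le e^{-t}v\le h$. Letting $t\to-\infty$ and then $j\to\infty$ shows that $\rho$ has potential $h$.

The solution $\bar\rho$ is stationary by injectivity. A nonzero steady state has potential $+\infty$ on an open set, hence everywhere, so it equals $\bar\rho$. By (3.3), every entire solution satisfies $v(\cdot,t)\le v(\cdot,t+s)\le\bar v$ for $s\ge0$. So (3.1) gives
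$$\rho^m\le v\le\bar v=\bar\rho^m.\tag{3.4}$$
Finally, the constant $\Lambda^{-1/(m-1)}$ is a subsolution. Taking it as $\rho_0$ in Theorem 2.2(4), using (3.4) and letting $t\to\infty$, we get $\bar\rho\ge\Lambda^{-1/(m-1)}$. ∎

**Proof of Theorem 2.2.** We may translate in time, and we take $x=0$. By (3.1), $\partial_tv$ is uniformly Hölder continuous. Interpolation therefore gives
$$|\rho_1-\rho_2|(0,0)\le C\sup_{0\le t\le1}|v_1-v_2|^\gamma(0,t).\tag{3.5}$$

*Part (1).* By (3.4) and (L3), $\int_{B_1}\rho^m(\cdot,0)\le C\underline h(0)$. Hölder continuity gives the first bound. If $\underline h(0)$ is large, then (L3) gives $h\ge\underline h(0)^{1/2}$ on a ball of radius $C^{-1}\log\underline h(0)$. Lemma 3.1 with $h_1=+\infty$, together with (3.4) and (3.5), gives the second bound.

*Part (3).* Lemma 3.1 gives $v_1(0,t-\delta)\le v_2(0,t)+Ce^{-\gamma R}$, and the same with the indices exchanged. Since $|\partial_tv_i|\le C$, (3.5) applies.

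*Part (2).* First, $\rho$ is nondecreasing in time. Indeed, in the Cauchy problem for $u$, comparison gives $k\,u(x,k^{m-1}\tau)\ge u(x,\tau)$ for $k\ge1$. So each $\rho_{h_j}$ is nondecreasing, and so is the limit.

Let $w=h-e^{-t}v=\int_{-\infty}^te^{-s}\rho^m\,ds$. Inside $B_2$ we have $\mathcal Lw=-e^{-t}\rho\le0$. Put
$$r_j=\tfrac12+2^{-j-1},\qquad t_j=2^{-j},\qquad w_j=\sup_{B_{r_j}}w(\cdot,t_j),$$
and let $B'$ be the ball of radius $(r_j+r_{j+1})/2$. For $s\le t_{j+1}$, monotonicity in time and Caccioppoli's inequality give, respectively,
$$\sup_{B'}\rho^m(\cdot,s)\le C2^je^sw_j,\qquad\int_{B'}e^{-s}\rho(\cdot,s)\le C4^jw_j.$$
The local maximum principle for subsolutions now yields
$$w_{j+1}\le C^{j+1}\int_{-\infty}^{t_{j+1}}\!\int_{B'}\rho^{m-1}\,e^{-s}\rho\,dx\,ds\le C^{j+1}w_j^{2-1/m}.$$
By Harnack's inequality, $w_0\le Ch(0)$. If $h(0)$ is small, then $w_j\to0$, so $\rho(0,0)=0$.

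Part (4) was proved above. The last assertion follows from (1), (2), (4) and Harnack's inequality. ∎

## 4. Barriers for a general reaction

Replace $(x,t)$ by $(\lambda x,\lambda ct)$. After rescaling $f$, equation (1.1) becomes
$$\mathcal N[\rho]:=\partial_t\rho-\Delta A(\rho)-f(\rho)=0,$$
where $A$ is a constant multiple of $\rho^m$. From now on $c=\lambda=1$, $d=\frac12$ and $D=A'(U)$. We extend $f$ as a $C^1$ function beyond $1$. The pressure $P=A'(\rho)/(m-1)$ satisfies
$$\partial_tP=(m-1)P\big(\Delta P+f(\rho)/\rho\big)+|\nabla P|^2.$$

**Correctors.** Put $B=A(U)''/U'=1-f(U)/U'$. Where $\zeta>\xi_0$,
$$\mathcal N[U(\zeta)]=U'(\zeta)\big[\zeta_t-1-D(\zeta)\Delta\zeta-B(\zeta)(|\nabla\zeta|^2-1)\big].\tag{4.1}$$
Recall that $A(U)'/U\to1$ at $\xi_0$. Also $U'/(1-U)$ has a positive limit at $+\infty$, because $f'(1)<0$. We compute
$$D'=(m-1)\frac{A(U)'}U,\qquad DU''=(B-D')U',\qquad B'=-f'(U)+(B-D')\frac{f(U)}{A(U)'}.$$
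Hence $D$ and $B$ are bounded and Lipschitz, $D\asymp\min(1,\xi-\xi_0)$, $B(\xi_0^+)=1$ and $B(+\infty)<0$.

We have $DW'=(2B-1)W$. Thus $W\to0$ at both ends, and $W/D\le C|W'|$ near them. The mean of $B$ with respect to $(W/D)\,d\xi$ is therefore $\frac12$. The mean of $D$ is $d=\frac12$. Define $\chi_1,\chi_2$ by $\chi_i(\xi_0)=0$ and
$$W\chi_1'=\int_{\xi_0}^\xi\big(\tfrac12-D\big)\frac WD,\qquad W\chi_2'=\int_{\xi_0}^\xi\big(\tfrac12-B\big)\frac WD.$$
Then $\chi_i'$ and $D\chi_i''$ are bounded, and
$$D\chi_1''+(2B-1)\chi_1'=\tfrac12-D,\qquad D\chi_2''+(2B-1)\chi_2'=\tfrac12-B.\tag{4.2}$$

Fix $\gamma>0$ with $f'\le-2\gamma$ near $1$. Fix a smooth nondecreasing $\kappa$ with $\kappa=0$ on $(-\infty,0]$ and $\kappa=1$ on $[1,\infty)$. Set $U_q:=U+q\kappa$, which is nondecreasing for small $|q|$.

**Lemma 4.1 (Barriers).** *There are $q_0,K>0$ with the following property. Let $q(t),L(t)$ be $C^1$ functions with*
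$$0<q\le q_0,\qquad q'\ge-\gamma q,\qquad L\ge\log^2q,\qquad|L'|\le1.$$
*Let $\xi(x,t)$ be smooth in an open set, and put*
$$\alpha=\Delta\xi,\qquad\beta=|\nabla\xi|^2-1,\qquad\mathcal E=\xi_t-1-\tfrac12(\alpha+\beta).$$
*Suppose that, where $|\xi|\le L$,*
$$L^2\big(\alpha^2+\beta^2+|\nabla_{x,t}(\alpha,\beta)|+|\Delta(\alpha,\beta)|\big)\le q,\qquad Kq\le\pm\mathcal E\le1.$$
*Then there is a supersolution $v^+$, respectively a subsolution $v^-$, which lies between $U_{\pm q}(\xi\mp K\sqrt q)$ and $U_{\pm3q}(\xi\pm K\sqrt q)$. It equals $0$ for $\xi\le\xi_0$ and $1\pm2q$ for $\xi\ge L$.*

*Proof.* For $\xi_0<\xi\le L$, let $\zeta=\xi+\alpha\chi_1(\xi)+\beta\chi_2(\xi)$. Write $\chi'=\alpha\chi_1'+\beta\chi_2'$, and define $\chi''$ likewise. Then $|\zeta-\xi|\le C\sqrt q\,D(\xi)$, and
$$\begin{aligned}
\zeta_t&=\xi_t+(1+\mathcal E)\chi'+O(q),\\
D(\zeta)\Delta\zeta&=D(\xi)(\alpha+\chi'')+O(q),\\
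B(\zeta)(|\nabla\zeta|^2-1)&=B(\xi)(\beta+2\chi')+O(q).
\end{aligned}$$
By (4.2), the bracket in (4.1) equals $(1+\chi')\mathcal E+O(q)$.

Take $v^\pm=U_{\pm2q}(\zeta)$. On the support of $\kappa$ we have $U\ge\frac12$ and $|U''|+|\kappa'|+|\kappa''|\le CU'$. There $U'$ is also bounded below unless $U$ is near $1$. Hence, for large $K$,
$$\pm\mathcal N[v^\pm]\ge(K/2-C)\,q\,U'(\zeta)+2(q'+2\gamma q)\,\kappa(\zeta)\ge2\gamma q\,\kappa(\zeta).$$
For $L-1\le\xi\le L$, interpolate between $U(\zeta)$ and $1$ with a cutoff function of $\xi-L$. This changes $v^\pm$ and $\mathcal N[v^\pm]$ by $O(e^{-L/C})=o(q)$. The functions $1\pm2q$ satisfy the required inequality. Finally, $v^\pm$ and $\nabla A(v^\pm)$ vanish at $\xi=\xi_0$, so the extension by zero satisfies it weakly. ∎

Lemmas 4.2 and 4.3 use paraboloid barriers, similar to those in [17].

**Lemma 4.2 (Spreading).** *The positivity set of a solution is nondecreasing in time. There is $C_0$ such that, if $\rho$ is a solution for $t\ge t_1-1$ and $\rho(x_1,t_1)\ge\varepsilon$, then*
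$$\rho(x,t_1+t)\ge1-C_0t^{-3/2}\qquad\text{whenever}\qquad t\ge|x-x_1|+C_0\big(\log^2t+\log\tfrac2\varepsilon\big).$$

*Proof.* Fix $q_1$ small and then $t_*$ large. For $t\ge t_*$, Lemma 4.1 applies to
$$q=q_1e^{-\gamma(t-t_*)}+t^{-3/2},\qquad L=3\log^2t,\qquad\xi=t-|x|-n\log t-K\int_{t_*}^tq.$$
The resulting subsolution has compact support and is at most $1-q_1$ at time $t_*$. So it suffices to show that $\rho\ge1-q_1$ on a given ball about $x_1$ at some time before $t_1+C\log(2/\varepsilon)$.

For small $b>0$, the function $(\alpha_0e^{4bt}-b|x-x_1|^2)_+$ is a subsolution of the pressure equation as long as its density stays below $1-q_1/2$. Indeed, this only requires $(m-1)(f(\rho)/\rho-2nb)\ge4b$. By Hölder continuity it lies below $P(\cdot,t_1)$ at $t=0$ if $\alpha_0=(\varepsilon/2)^C$. Taking $b$ small enough proves both assertions. ∎

**Lemma 4.3 (Wetting).** *There is $C_1$ such that the following hold.*

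1. *If $P(\cdot,t_1)=0$ on $B_r(x)$ and $P\le r^2/C_1$ on $B_r(x)\times[t_1,t_2]$, where $t_2\le t_1+1$, then $P(x,t_2)=0$.*
2. *If $\rho$ is a front and $\rho(x,t_2)>0$, then $\rho(x,t_2+t)\ge1-C_1t^{-3/2}$ for $t>0$.*

*Proof.* For (1), use the supersolution $b(t)|\cdot-x|^2$ with $b'=C(b^2+b)$.

For (2), let $\varepsilon_j$ be the maximum of $P$ on $B_1(x)\times[t_2-j-1,t_2-j]$. The ball $B_1(x)$ is dry at early times. By (1), the radius of the dry ball decreases by at most $\sqrt{C_1\varepsilon_j}$ in the $j$-th interval. Hence $\sum_j\sqrt{C_1\varepsilon_j}\ge1$, and $\varepsilon_j\ge C^{-1}(1+j)^{-4}$ for some $j\ge0$. Now apply Lemma 4.2. ∎

## 5. Large time behaviors for a general reaction

We follow the free boundary as it approaches a fixed point, which we take as the origin. The exponential of its phase turns out to solve, approximately, the heat equation on $\mathbb S$.

**Notation.** Let $S_s$ be the heat semigroup of $\mathbb S$, with kernel $p_s$. For $0<s\le1$ and $j\le6$,
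$$p_s\le Cs^{-\frac{n-1}2}e^{-|\omega-\omega'|^2/4s},\qquad|\nabla^jp_s|\le Cs^{-j/2}\Big(1+\frac{|\omega-\omega'|}{\sqrt s}\Big)^jp_s.\tag{5.1}$$
The first bound holds because its right side, multiplied by $e^{(n-1)^2s/4}$, is a supersolution. The second is the estimate of Hsu [18] and of Stroock and Turetsky [19] for compact manifolds.

Let $R$ be large, $-R<t<0$ and $\omega=x/|x|$. Put
$$s(t)=\frac1{2|t|}-\frac1{2R},\qquad\ell(t)=2t^2s(t)=\frac{|t|(R+t)}R\asymp\min(|t|,R+t).$$
For a bounded function $\psi\ge0$ on $\mathbb S$, define
$$\psi^*(\omega)=\sup_{\omega'}\frac{\psi(\omega')}{(1+R|\omega-\omega'|)^n},\qquad\Theta=S_{s(t)}\psi,\qquad\hat\Theta=S_{s(t)}(1+\psi^*).$$
For a function $Z(\omega,t)$, write
$$\xi[Z]:=|x|+t-\tfrac{n-1}2\log|t|+\log Z.$$
We say that $(\mathrm H_{\eta,N})$ holds at time $t$ if
$$\rho\ge U_{-\eta}(\xi[\Theta]-\eta)\qquad\text{wherever}\quad\Theta\ge\eta\hat\Theta\ \text{ and }\ |\xi[\Theta]|\le N.$$

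**Proposition 5.1 (Propagation of the phase).** *Given $M$ and a small $\varepsilon>0$, there is $\eta\in(0,\varepsilon)$ such that the following holds for every sufficiently large $\ell_0$. Let $R\ge4\ell_0$, $t_0=\ell_0-R$ and $\int\psi^*\le M$.*

*(a) If $\rho\le U_\eta(\xi[\Theta+\eta\hat\Theta])$ at time $t_0$, then $\rho\le U_\varepsilon(\xi[\Theta+\varepsilon\hat\Theta])$ for $t_0\le t\le-\ell_0$.*

*(b) If $\rho$ is a solution for $t\ge-R$ and $(\mathrm H_{\eta,\ell_0})$ holds on $[t_0-\ell_0/2,t_0]$, then $(\mathrm H_{\varepsilon,1})$ holds on $[t_0,-\ell_0]$.*

*Proof.* Choose $\eta\ll\varepsilon^2$. The constants $C$ below may depend on $M$ and $\eta$, but not on $R$ or $\ell_0$. Throughout, $\ell\ge\ell_0/4$ is large.

*Step 1. Kernel estimates.* We claim that
$$1\le\hat\Theta\le C|t|^{n-1},\qquad|\nabla^j\Theta|+|\nabla^j\hat\Theta|\le C(s^{-1/2}\log\ell)^j\,\hat\Theta,\tag{5.2}$$
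$$\hat\Theta(\omega',t-\ell/2)\le\ell^C\big(1+|\omega-\omega'|/\sqrt s\big)^n\,\hat\Theta(\omega,t).\tag{5.3}$$
By definition, $\psi^*(\omega')\le(1+R|\omega-\omega'|)^n\psi^*(\omega)$, and so $\psi^*\le CR^{n-1}$.

- If $|t|\ge R/2$, then $R\sqrt s\le\sqrt{2\ell}$. So $\hat\Theta$ is within a factor $C\ell^{n/2}$ of $1+\psi^*$.
- If $|t|\le R/2$, then $\ell\asymp|t|\asymp1/s$. So $\hat\Theta\le C\ell^{(n-1)/2}$.

This proves (5.3) and the first part of (5.2). For the derivatives, use (5.1). In both cases the region $|\omega-\omega'|>\sqrt s\log\ell$ contributes at most $s^{-j/2}\ell^Ce^{-(\log\ell)^2/8}\hat\Theta$.

*Step 2. The barriers.* Let $\nu=1/100$ and $L=\log^3\ell$. Put
$$q=\eta e^{-\gamma(t-t_0)}+\ell^{-5/4},\qquad\sigma=\eta+K\sqrt{2\eta}+(K+1)\int_{t_0}^tq,\qquad b=\eta+\int_{t_0-\ell_0/2}^t\ell^{-1-\nu},$$
with $\sigma=\sigma(t_0)$ for $t<t_0$. On $[t_0,-\ell_0]$ we have $q,b\le2\eta$, and $\sigma$ is at most a fixed multiple of $\sqrt\eta$.

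Let $F(z)=ze^{-\eta/z}$ for $z>0$, and $F=0$ otherwise. This function is convex and nondecreasing, with $z-\eta\le F(z)\le z_+$. Set
$$Z^+=\Theta+\eta\hat\Theta,\qquad z=\Theta/\hat\Theta-b,\qquad Z^-=\hat\Theta F(z),\qquad\xi^\pm=\xi[Z^\pm]\pm\sigma.$$
We use $\xi^-$ only where $z>\frac12\ell^{-2\nu}$.

The function $Z^+$ solves $Z_t=\Delta_{\mathbb S}Z/(2t^2)$. The function $Z^-$ is a subsolution of this equation, because $(u,v)\mapsto vF(u/v)$ is convex and $b$ increases.

Where $|\xi^\pm|\le L$ we have $\big||x|-|t|\big|\le C|t|^{2\nu}$. By (5.2) and the bound $|(\log F)^{(j)}|\le Cz^{-2j}$,
$$|\nabla_x^j\partial_t^k\log Z^\pm|\le\ell^{-0.45(j+2k)}\qquad(k\le1,\ 1\le j+2k\le4).$$
Moreover,
$$\begin{aligned}
\mathcal E&=\pm\sigma'+\frac{n-1}2\Big(\frac1{|t|}-\frac1{|x|}\Big)+\frac1{Z^\pm}\Big(Z^\pm_t-\frac{\Delta_{\mathbb S}Z^\pm}{2|x|^2}\Big)\\
&=\pm\sigma'+\frac1{Z^\pm}\Big(Z^\pm_t-\frac{\Delta_{\mathbb S}Z^\pm}{2t^2}\Big)+O(\ell^{-3/2}).
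\end{aligned}$$
So Lemma 4.1 gives barriers $v^\pm$, which vanish near $x=0$. Comparison with $v^+$ proves (a).

*Step 3. The lower bound.* We show that $\rho\ge v^-$ on
$$\mathcal D=\{t_0\le t\le-\ell_0,\ z\ge\ell^{-2\nu},\ \xi^-\le L\}.$$
Since $Z^-\ge\Theta-3\eta\hat\Theta$, this implies (b). Where $z\ge\ell^{-2\nu}$ we have $\Theta\ge\eta\hat\Theta$ and
$$\xi^-+\sigma\le\xi[\Theta]\le\xi^-+C\ell^{2\nu}.\tag{5.4}$$
So $\rho\ge v^-$ at time $t_0$, by hypothesis.

We continue by induction over time intervals of length $\ell_0/4$. By Kato's inequality, it suffices to prove $\rho>1-q$ at each $(x,t)\in\mathcal D$ with $\xi^-\ge\xi_0$ and with either $z=\ell^{-2\nu}$ or $\xi^-=L$. Fix such a point, with $x=r\omega$. The claim is already known up to time $t_1=t-\ell/2$. Put $s_1=s(t_1)$, so that $s-s_1\asymp s$.

Jensen's inequality gives
$$S_{s-s_1}\big[Z^-(\cdot,t_1)\big](\omega)\ge Z':=\hat\Theta\,F\big(z+b(t)-b(t_1)\big)\ge\max\big(Z^-,\,e^{-C\ell^\nu}\hat\Theta\big).$$
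By (5.1) and (5.3), the directions at distance more than $\ell^\nu\sqrt s$ from $\omega$ contribute at most $e^{-\ell^{2\nu}/C}\hat\Theta\le Z'/2$ to the left side. So there is $\omega_1$ such that $Z_1:=Z^-(\omega_1,t_1)$ satisfies
$$Z_1\,e^{-|\omega-\omega_1|^2/4(s-s_1)}\ge\ell^{-C}Z',\qquad|\omega-\omega_1|\le\ell^\nu\sqrt s.\tag{5.5}$$
By (5.3), $F(z(\omega_1,t_1))\ge e^{-C\ell^\nu}$. Hence $z(\omega_1,t_1)\ge\ell^{-\nu}/C>\ell(t_1)^{-2\nu}$.

Choose $x_1=r_1\omega_1$ with $\xi^-(x_1,t_1)=1$. Then $\rho(x_1,t_1)\ge\frac14$. This follows from the induction if $t_1\ge t_0$, and from the hypothesis and (5.4) otherwise. The definition of $\xi^-$ gives
$$r_1-r=t-t_1+\log(Z^-/Z_1)-\xi^-(x,t)+O(1)\ge t-t_1-C\ell^{2\nu}.$$
For any $r_1>r$ we have the elementary inequality
$$|r_1\omega_1-r\omega|\le r_1-r+\frac{rr_1|\omega-\omega_1|^2}{2(r_1-r)}.\tag{5.6}$$
Since $\frac{tt_1}{2(t-t_1)}=\frac1{4(s-s_1)}$, the last term is at most $\frac{|\omega-\omega_1|^2}{4(s-s_1)}+1$. With (5.5), this gives
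$$|x-x_1|\le t-t_1+\log(Z^-/Z')-\xi^-(x,t)+C\log\ell.$$
If $\xi^-=L$, we use $Z^-\le Z'$. If $z=\ell^{-2\nu}$, we use $\log(Z^-/Z')\le-\eta\ell^{2\nu}+C\ell^\nu$. In both cases $|x-x_1|\le t-t_1-L/2$. Lemma 4.2 now gives $\rho(x,t)\ge1-C\ell^{-3/2}>1-q$. ∎

**Remark 5.1.** Fix $\ell_0$. For $t\in[t_0-\ell_0/2,t_0]$ we have $\hat\Theta\asymp1+\psi^*$. The directions with $R|\omega-\omega'|>N$ contribute $o(1)\hat\Theta$ to $\Theta(\omega,t)$ as $N\to\infty$. Both statements are uniform in $R$.

**Remark 5.2.** The conclusion of (a) gives $\rho(0,-\ell_0)=0$, by (5.2). If $\int\psi\ge\varepsilon\int(1+\psi^*)$, then $\Theta\ge\varepsilon\hat\Theta$ in some direction. In that case the conclusion of (b) gives $\rho(x,-\ell_0)\ge\frac14$ for some $|x|\le2\ell_0$.

**Proof of Theorem 2.3.** By comparison, $\rho(\cdot,1)\ge C^{-1}$ on $E$. So Lemma 4.2 proves the theorem at points within a bounded distance of $\Omega$.

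Now let the origin be far from $\Omega$, and define the large number $R$ by $\Xi(0,R)=0$. Then $\operatorname{dist}(0,\Omega)=R+O(\log R)$ and
$$\Xi(0,t)=t-R-\tfrac{n-1}2\log(t/R).$$
By Lemma 4.2, it suffices to prove
$$\rho(0,R-C)=0,\qquad\max_{B_C}\rho(\cdot,R+C)\ge\tfrac14.\tag{5.7}$$

Put $r(\omega)=\inf\{r>0:r\omega\in\Omega\}$ and $\psi=R^{(n-1)/2}e^{R-r(\omega)}$. Writing $\Xi(0,R)=0$ in polar coordinates gives $\int\psi\ge C^{-1}$. Since $\Omega$ is a union of balls of fixed radius,
$$\psi^*(\omega)\le CR^{\frac{n-1}2}\int_\Omega e^{R-|y|}\big(1+R\,|\omega-y/|y||\big)^{-n}dy.$$
Hence $\int\psi^*\le C$. Fix $\varepsilon$ as in Remark 5.2, and then $\eta$ and $\ell_0$.

At time $t_0$ we have $\hat\Theta\ge\ell_0^{-C}\psi$, so $\xi[\Theta+\eta\hat\Theta]\ge\ell_0/2$ on $\Omega$. Thus Proposition 5.1(a) applies to $\rho(\cdot,\cdot-t_0)$.

Next let $t\in[t_0-\ell_0/2,t_0]$ and $\Theta\ge\eta\hat\Theta$. By Remark 5.1 there is $\omega'$ with $R|\omega-\omega'|\le C$ and $\psi(\omega')\asymp\Theta(\omega,t)$. If also $|\xi[\Theta]|\le\ell_0$, then $x$ lies within a bounded distance of $r(\omega')\omega'\in\Omega$. By Lemma 4.2, Proposition 5.1(b) applies to $\rho(\cdot,\cdot+R+C)$ for a large $C$. Remark 5.2 now gives (5.7). ∎

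## 6. Classification of fronts

For a front, let $T_0(x)=\inf\{t:\rho(x,t)>0\}$. By Lemmas 4.2 and 4.3, $T_0$ is finite and
$$\rho(x,t)=0\ \text{ for }t\le T_0(x),\qquad\rho(x,t)\ge1-C_1(t-T_0(x))^{-3/2}\ \text{ for }t>T_0(x),\tag{6.1}$$
$$|T_0(x)-T_0(y)|\le|x-y|+C\log^2(2+|x-y|).\tag{6.2}$$
The constants do not depend on the front. So for each $\theta>0$, the fronts with $\theta\le\rho(0,0)\le1-\theta$ form a compact set.

### Sliding

The positivity set may be disconnected in the past, so the strong maximum principle takes the following form.

**Lemma 6.1 (Contact).** *Let $u\le v$ be fronts with $u(0,0)=v(0,0)>0$. Let $O$ be the component of $\{u(\cdot,0)>0\}$ which contains $0$. Then $u=v$ on $\bar O\times(-\infty,0]$.*

*Proof.* A point $(x,t)$ with $x\in O$, $t\le0$ and $u(x,t)>0$ is joined to $(0,0)$ inside $\{u>0\}$ by a vertical segment and a path in $O\times\{0\}$. The strong maximum principle gives $u=v$ there. By continuity, $v(x,\cdot)$ vanishes at the last zero of $u(x,\cdot)$, and hence at all earlier times. ∎

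**Lemma 6.2 (Sliding).** *There is $\theta>0$ with the following property. Let $u,v$ be fronts such that $T_0^v-T_0^u$ is bounded above. Then*
$$\tau^*=\inf\{\tau:u\le v(\cdot,\cdot+\tau')\text{ for all }\tau'\ge\tau\}$$
*is finite. Along a common sequence of translations, $u$ and $v(\cdot,\cdot+\tau^*)$ converge to fronts $u_\infty\le v_\infty$ with $u_\infty(0,0)=v_\infty(0,0)\in[\theta,1-\theta]$.*

*Proof.* We first show that if $u\le v$ on $\{u\ge\theta,\ v\le1-\theta\}$, then $u\le v$ everywhere. In that case $(u-v)_+=w_1+w_2$, where $w_1$ is supported in $\{u\le\theta\}$ and $w_2$ in $\{u\ge v\ge1-\theta\}$. The supports are disjoint, so each $w_i$ satisfies Kato's inequality.

For small $\theta$ we have $f'\le-2\gamma$ on $[1-\theta,1]$. Testing with $e^{-\delta\langle x\rangle-\delta\langle t\rangle}$, for small $\delta$, gives $w_2=0$.

By (6.2) there is a smooth $\tilde T$ such that $\tilde T-T_0^u$, $\nabla\tilde T$ and $\Delta\tilde T$ are bounded. By (6.1), $w_1$ is supported in $\{|t-\tilde T|\le C\}$. Test with $\varphi=e^{-k(t-\tilde T)-\langle x\rangle}$, where $k=\|f'\|_\infty+1$. This gives
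$$k\iint w_1\varphi\le\big(CA'(\theta)+\|f'\|_\infty\big)\iint w_1\varphi.$$
Since $A'(0)=0$, we get $w_1=0$ for small $\theta$.

For large $\tau$, the set $\{u\ge\theta,\ v(\cdot,\cdot+\tau)\le1-\theta\}$ is empty by (6.1). For very negative $\tau$ the ordering fails. So $\tau^*$ is finite. There are $\tau_k\to\tau^*$ for which the ordering fails, and so there are points at which
$$u>v(\cdot,\cdot+\tau_k),\qquad u\ge\theta,\qquad v(\cdot,\cdot+\tau_k)\le1-\theta.$$
Translate these points to the origin and use compactness. ∎

**Lemma 6.3 (Cone monotonicity and rigidity).**

1. *Every front satisfies $\rho(x,t)\le\rho(x+y,t+\tau)$ for $\tau\ge|y|$. The function $T$ is well defined, $T$ and $T_0$ are $1$-Lipschitz, and $|T-T_0|\le C$.*
2. *Let $e\in\mathbb S$, and let $\rho_k$ be fronts with $T_k(se)\to-s$ for every $s\in\mathbb R$. Given $\eta>0$ and a compact set, for large $k$ we have on that set*
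$$U_{-\eta}(t+e\cdot x-\eta)\le\rho_k\le U_\eta(t+e\cdot x+\eta).$$

*Proof.* (1) It suffices to treat $y$ so small that any front with $\rho(0,0)\ge\theta$ is positive on $B_{|y|}\times\{0\}$. Apply Lemma 6.2 to $u=\rho$ and $v=\rho(\cdot+y,\cdot)$, and suppose that $\tau^*>|y|$. By Lemma 6.1,
$$u_\infty(x,t)=u_\infty(x+y,t+\tau^*)\quad\text{on }\bar O\times(-\infty,0].$$
So $O+y$ is a component of $\{u_\infty(\cdot,\tau^*)>0\}$. It contains $0$, and hence it contains $O$. By iteration, $u_\infty(-jy,-j\tau^*)=u_\infty(0,0)$ for all $j\ge1$. This contradicts (6.1) and (6.2).

If $\rho(x,t)=\rho(x,t+\tau)=\frac12$ with $\tau>0$, then Lemma 6.1 gives $\rho(x,t-j\tau)=\frac12$ for all $j$. This is impossible, so $T$ is well defined. The remaining assertions follow from the monotonicity and (6.1).

(2) Any limit $\rho$ of the $\rho_k$ is a front with $\rho(-se,s)=\frac12$ for all $s$. For $\tau>0$, the ordered fronts $\rho$ and $\rho(\cdot-\tau e,\cdot+\tau)$ touch at $(-se,s)$. By (1), for $s>0$ the corresponding component contains $B_s$. Letting $s\to\infty$ in Lemma 6.1 shows that the two fronts coincide. Then (1) gives
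$$\rho(x,t)\le\rho(x+y,\,t+|y-\tau e|-\tau)\to\rho(x+y,\,t-e\cdot y)\quad\text{as }\tau\to\infty.$$
So $\rho$ is a function of $t+e\cdot x$. Its profile lies on the stable manifold of the saddle $(1,0)$ of the traveling wave equation, and hence equals $U$.

Thus $\rho_k\to U(t+e\cdot x)$ locally uniformly. On a compact set of $\mathbb R^n$, all $\rho_k$ vanish before a fixed time. Finitely many applications of Lemma 4.3(1) show that, for large $k$, $\rho_k=0$ locally where $t+e\cdot x\le\xi_0-\eta/2$. These two facts give the stated bounds. ∎

By Lemma 6.3(1), $T$ depends continuously on the front, locally uniformly.

### The measure at infinity

Put $\psi_r(\omega)=r^{(n-1)/2}e^{-r-T(r\omega)}$.

**Proposition 6.1.** *For every front with $T(0)=0$ there is a measure $\mu$ with $C^{-1}\le\mu(\mathbb S)\le C$ and*
$$\|\psi_r-S_{1/(2r)}\mu\|_{L^1(\mathbb S)}\to0\quad\text{as }r\to\infty.$$
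*The constant and the convergence are uniform over all such fronts.*

*Proof.* Let $\phi(x)=-T(x)-|x|$. It is nonincreasing along rays, and $|\phi(r\omega)-\phi(r\omega')|\le r|\omega-\omega'|$.

*Step 1. Choice of radii.* Use Proposition 5.1(a) with $\psi=0$, after translating time so that $T(0)=-\ell_0$. Its conclusion is false by Remark 5.2, so its hypothesis fails for every large $R$. This gives a point with $|x|\le R+C\log R$ and $T(x)\le C-R$. Then $|x|\ge R-C$ and $\phi(x)\ge-C\log R$.

It follows that the nonincreasing function $I(r)=\int e^{\phi(r\omega)}d\omega$ is at least $r^{-C}$ for large $r$. So there is a sequence $R\to\infty$ along which
$$I(R-2\sqrt R)\,/\,I(R+2\sqrt R)\to1.$$
For each such $R$, translate time by an amount $\tau_R=O(\log R)$ so that
$$\psi(\omega):=R^{\frac{n-1}2}e^{\phi((R-\sqrt R)\omega)}$$
has integral $1$. Since $\log\psi$ is $R$-Lipschitz, $\int\psi^*\le C$.

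Choose $\delta_R\to0$, with $\delta_R\ge1/R$, so slowly that the set
$$\mathcal A=\big\{\omega:\ \psi(\omega)\ge\delta_R,\quad\phi((R-2\sqrt R)\omega)-\phi((R+2\sqrt R)\omega)\le\delta_R\big\}$$
satisfies $\int_{\mathbb S\setminus\mathcal A}\psi\to0$.

Fix $N$ and let $\omega_R\in\mathcal A$. Compare $T(r\omega)$ with the values of $T$ at $(R\pm2\sqrt R)\omega_R$, using Lemma 6.3(1) and (5.6). This gives
$$\phi(r\omega)-\phi(R\omega_R)\to0\quad\text{uniformly for }|r-R|\le\sqrt R,\ \ R|\omega-\omega_R|\le N.\tag{6.3}$$
In particular $\psi(\omega)/\psi(\omega_R)\to1$ there. Also $\phi(R\omega_R)=O(\log R)$. So, after a rotation, Lemma 6.3(2) applies to the fronts centered at the points $\big((R-\phi(R\omega_R))\omega_R,-R\big)$. For any $\eta'>0$ and large $R$, we obtain
$$U_{-\eta'}(\xi[\psi]-\eta')\le\rho\le U_{\eta'}(\xi[\psi]+\eta')\tag{6.4}$$
whenever $R\operatorname{dist}(\omega,\mathcal A)$, $|t+R|$ and $|\xi[\psi]|$ are all at most $N$.

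*Step 2. The hypotheses of Proposition 5.1.* Fix $\varepsilon$, and then $\eta$ and $\ell_0$. These do not depend on the front.

For (b) we use the datum $\psi^-=\psi\mathbf 1_{\mathcal A}$. Let $t\in[t_0-\ell_0/2,t_0]$ and $\Theta\ge\eta\hat\Theta$. By Remark 5.1 and (6.3), $R\operatorname{dist}(\omega,\mathcal A)$ is bounded and $C^{-1}\psi\le\Theta\le(1+o(1))\psi$. So (6.4) gives $(\mathrm H_{\eta,\ell_0})$ for large $R$.

For (a) we use $\psi^+=\psi+N'\psi\mathbf 1_{\mathcal B}$, where $\mathcal B=\{\operatorname{dist}(\cdot,\mathcal A)>1/R\}$ and $N'$ is a large constant. We have
$$\int(\psi\mathbf 1_{\mathcal B})^*\le C\int_{\mathbb S\setminus\mathcal A}\psi\to0.$$
Suppose that $\rho(x,t_0)>0$. Then $t_0+|x|+\phi(x)\ge-C$. Since $\phi\le C\log R$, this forces $|x|\ge R-\sqrt R$, and hence $\xi[\psi]\ge-C$. There are two cases.

- If $\omega\in\mathcal B$, then $\hat\Theta\ge N'\psi/C$. So $U_\eta(\xi[\Theta+\eta\hat\Theta])\ge1$ when $N'$ is large.
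- If $\omega\notin\mathcal B$, then $\Theta+\eta\hat\Theta\ge(1+\eta/2)\psi$ by (6.3). The required inequality follows from (6.4) when $\xi[\psi]\le N$. It is trivial when $\xi[\psi]>N$ and $N$ is large.

*Step 3. The limit $R\to\infty$.* Take one small value of $\varepsilon$. Remark 5.2 and Lemma 4.2 show that the translated fronts satisfy $|T(0)|\le C$. Thus $|\tau_R|\le C$ for large $R$, with $C$ independent of the front.

Pass to a subsequence along which $\tau_R$ converges, $\psi\rightharpoonup\mu$ and $1+\psi^*\rightharpoonup\hat\mu$. Then $\mu(\mathbb S)=1$ and $\hat\mu(\mathbb S)\le C$. It suffices to prove the proposition for the front translated by $\lim\tau_R$.

For every $\varepsilon$ we have $\psi^\pm-\psi\to0$ and $((\psi^\pm)^*-\psi^*)_+\to0$ in $L^1$. Now put $\Theta=S_{1/(2|t|)}\mu$ and $\hat\Theta=S_{1/(2|t|)}\hat\mu$. In the limit, Proposition 5.1 gives, for all $t\le-\ell_0(\varepsilon)$,
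$$\rho\le U_\varepsilon(\xi[\Theta+\varepsilon\hat\Theta]),\qquad\text{and}\qquad\rho\ge U_{-\varepsilon}(\xi[\Theta]-\varepsilon)\ \text{ where }\Theta>\varepsilon\hat\Theta,\ |\xi[\Theta]|<1.$$
By (5.2), $\Theta$ and $\hat\Theta$ change by $o(1)\hat\Theta$ over the times $|t+r|\le C\log r$.

At $x=r\omega$, use the first inequality at a time when its phase equals $-\varepsilon$. If $\Theta(\omega,-r)\ge2\varepsilon\hat\Theta(\omega,-r)$, use the second at a time when $\xi[\Theta]=2\varepsilon$. Both times are $-r+O(\log r)$, and they bound $T(r\omega)$ from below and from above. We conclude that
$$|\psi_r-S_{1/(2r)}\mu|\le C\varepsilon\,S_{1/(2r)}\hat\mu\qquad\text{for }r\ge r(\varepsilon),$$
with $r(\varepsilon)$ independent of the front. Integrating over $\mathbb S$ completes the proof. ∎

**Proof of Theorem 2.4.** Lemma 6.3 and Proposition 6.1 give the assertions that precede (1). For fixed $r$, $\psi_r$ depends continuously on the front. Since the convergence in Proposition 6.1 is uniform, $\mu[\rho]$ also depends continuously on $\rho$.

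*Translations.* The effect of a time translation is clear. For $\varphi\in C(\mathbb S)$,
$$\int\varphi\,d\mu=\lim_{R\to\infty}\frac1R\int_{R<|x|<2R}\varphi(x/|x|)\,|x|^{-\frac{n-1}2}e^{-|x|-T(x)}dx.$$
Since $|x-y|=|x|-y\cdot\omega+o(1)$, a change of variables gives (3). Apply the bound $C^{-1}\le\mu(\mathbb S)\le C$ to $\rho(\cdot+x,\cdot+T(x))$. This gives (2).

*Order and injectivity.* Clearly $u\le v$ implies $\mu[u]\le\mu[v]$. Conversely, let $\mu[u]\le\mu[v]$. By (2), Lemma 6.2 applies. Suppose that $\tau^*>0$. By (3) and continuity, $e^{\tau^*}\mu[u_\infty]\le\mu[v_\infty]$. Proposition 6.1 then gives
$$\int_{\mathbb S}\big(e^{\tau^*}\psi_r[u_\infty]-\psi_r[v_\infty]\big)_+\to0.\tag{6.5}$$

Take $O$ from Lemma 6.1. For $t\le0$, the functions $u_\infty\mathbf 1_O$ and $u_\infty\mathbf 1_{\mathbb R^n\setminus O}$ are continuous, and they are classical solutions where they are positive. Taking their maximum with $\delta$ and letting $\delta\to0$ shows that both are subsolutions. They are never positive at the same point, and their sum is a solution. So each is a solution.

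Let $w$ be $u_\infty\mathbf 1_O$, continued as a solution for $t>0$. Then $w$ is a front. Where $T^w<0$ we have $T^w=T^{u_\infty}=T^{v_\infty}$. Elsewhere $\psi_r[w]\le r^{(n-1)/2}e^{-r}$. So (6.5) gives $\mu[w]=0$, which contradicts Proposition 6.1. Hence $\tau^*\le0$ and $u\le v$.

*Surjectivity.* First let $\psi$ be smooth and positive on $\mathbb S$. For very negative $t$, Lemma 4.1 applies with
$$q=|t|^{-5/4},\qquad L=\log^3|t|,\qquad\xi^\pm=\xi[\psi]\pm4(K+1)|t|^{-1/4},$$
because $\mathcal E=\pm(K+1)q+O(L/t^2)$. The resulting barriers satisfy $v^-\le U(\xi[\psi])\le v^+$.

Take the solutions that start from $U(\xi[\psi])$ at $t=-j$. A subsequence converges to an entire solution which lies between $v^-$ and $v^+$ for very negative $t$. It is a front, and $\psi_r\to\psi$.

A general $\mu\ne0$ is a weak limit of such densities. By (2), the corresponding fronts have bounded $T(0)$. So a subsequence converges to a front, whose measure is $\mu$ by continuity. The same compactness, together with injectivity, shows that the inverse map is continuous. ∎

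## References

1. D. G. Aronson, Density-dependent interaction-diffusion systems, in *Dynamics and Modelling of Reactive Systems*, Academic Press, 1980.
2. H. Berestycki, F. Hamel, Generalized transition waves and their properties, *Comm. Pure Appl. Math.* 65 (2012).
3. Z. Biró, Stability of travelling waves for degenerate reaction-diffusion equations of KPP-type, *Adv. Nonlinear Stud.* 2 (2002).
4. M. Bonforte, J. L. Vázquez, A priori estimates for fractional nonlinear degenerate diffusion equations on bounded domains, *Arch. Ration. Mech. Anal.* 218 (2015).
5. J. Carrillo, Entropy solutions for nonlinear degenerate problems, *Arch. Ration. Mech. Anal.* 147 (1999).
6. B. E. J. Dahlberg, C. E. Kenig, Nonnegative solutions of the initial-Dirichlet problem for generalized porous medium equations in cylinders, *J. Amer. Math. Soc.* 1 (1988).
7. E. DiBenedetto, U. Gianazza, V. Vespri, *Harnack's Inequality for Degenerate and Singular Parabolic Equations*, Springer, 2012.
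8. Y. Du, F. Quirós, M. Zhou, Logarithmic corrections in Fisher-KPP type porous medium equations, *J. Math. Pures Appl.* 136 (2020).
9. P. C. Fife, J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, *Arch. Ration. Mech. Anal.* 65 (1977).
10. B. H. Gilding, R. Kersner, *Travelling Waves in Nonlinear Diffusion-Convection Reaction*, Birkhäuser, 2004.
11. H. Guo, K. Wang, Some new bistable transition fronts with changing shape, arXiv:2404.09237.
12. H. Guo, K. Wang, M. Zhou, The Hamel-Nadirashvili conjecture for the Fisher-KPP equation, arXiv:2610.27896.
13. M. E. Gurtin, R. C. MacCamy, On the diffusion of biological populations, *Math. Biosci.* 33 (1977).
14. F. Hamel, Bistable transition fronts in $\mathbb R^N$, *Adv. Math.* 289 (2016).
15. F. Hamel, N. Nadirashvili, Travelling fronts and entire solutions of the Fisher-KPP equation in $\mathbb R^N$, *Arch. Ration. Mech. Anal.* 157 (2001).
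16. F. Hamel, L. Rossi, Asymptotic one-dimensional symmetry for the Fisher-KPP equation, arXiv:2207.05147.
17. Q. He, Porous medium type reaction-diffusion equation: large time behaviors and regularity of free boundary, arXiv preprint, 2024.
18. E. P. Hsu, Estimates of derivatives of the heat kernel on a compact Riemannian manifold, *Proc. Amer. Math. Soc.* 127 (1999).
19. D. W. Stroock, J. Turetsky, Upper bounds on derivatives of the logarithm of the heat kernel, *Comm. Anal. Geom.* 6 (1998).
20. S. Kamin, P. Rosenau, Convergence to the travelling wave solution for a nonlinear reaction-diffusion equation, *Rend. Lincei Mat. Appl.* 15 (2004).
21. R. Monneau, J.-M. Roquejoffre, V. Roussier-Michon, Travelling graphs for the forced mean curvature motion in an arbitrary space dimension, *Ann. Sci. Éc. Norm. Supér.* 46 (2013).
22. B. Perthame, F. Quirós, J. L. Vázquez, The Hele-Shaw asymptotics for mechanical models of tumor growth, *Arch. Ration. Mech. Anal.* 212 (2014).
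23. M. Pierre, Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure, *Nonlinear Anal.* 6 (1982).
24. J. L. Vázquez, *The Porous Medium Equation*, Oxford University Press, 2007.
25. K. Wang, Lipschitz property of bistable or combustion fronts and its applications, arXiv:2010.11615.
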